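\documentclass[11pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsthm,amsfonts,amsmath,amssymb}
\usepackage{enumerate}
\usepackage[all]{xy}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Hot}{\mathcal{H}}
\newcommand{\Hk}{\mathcal{H}_{\kappa}}
\newcommand{\Spc}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\UU}{{\mathrm{U}_{\alpha}}}
\newcommand{\UUt}{{\widetilde{\mathrm{U}}_{\alpha}}}
\newcommand{\sSets}{\mathbf{sSets}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\pr}{\mathrm{pr}}
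\DeclareMathOperator{\Ho}{Ho}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Out}{Out}

\begin{document}
\title{Uniqueness of the simplicial model}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that the homotopy category of spaces has a unique finitely complete enhancement. Hence every model of type theory with this homotopy category is equivalent to Voevodsky's, and every model category with this homotopy category is Quillen equivalent to simplicial sets. We also prove Grothendieck's ``inspiring assumption'': every self-equivalence of the homotopy category is uniquely isomorphic to the identity.
\end{abstract}

\maketitle

Univalent foundations rest on the proposal that types are homotopy types. Voevodsky realised this proposal with Kan complexes, and showed that they carry a univalent universe $\pi \colon \UUt \to \UU$ \cite{klv,kl:simplicial}. We show here that, up to equivalence, the proposal has no other realisation.

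Write $\Hot$ for the homotopy category of unbased spaces. We regard it as a bare category, with no record of higher homotopies or of which squares are homotopy pullbacks. We prove the following.
\begin{enumerate}[(a)]
\item Every self-equivalence of $\Hot$ is isomorphic to the identity, by a unique isomorphism (Corollary~\ref{cor:grothendieck}).
\item If a quasi-category $\cC$ has finite limits, then every equivalence of categories $\Ho\cC \simeq \Hot$ comes from an equivalence between $\cC$ and the quasi-category of spaces (Theorem~\ref{thm:enhancement}). In particular, every model category with homotopy category $\Hot$ is Quillen equivalent to $\sSets$ (Corollary~\ref{cor:model-cats}).
\item If a model of type theory with $\mathsf{Id}$-, $\mathsf{1}$- and $\Sigma$-types has homotopy category $\Hot$, then its dependent types are equivalent to Kan fibrations. It then contains Voevodsky's universes, and all its univalent families are restrictions of these (Theorem~\ref{thm:type-theory}).
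\end{enumerate}
We prove these also for spaces with fewer than $\kappa$ cells, where $\kappa$ is any uncountable cardinal.

The reader will need classical homotopy theory, as in \cite{whitehead}. Model categories and quasi-categories enter only in the last section; for these, \cite{hovey} and \cite{cisinski:book} suffice.

All three results come from one theorem, which characterises the identity functor of $\Hot$. In Section~\ref{sec:1}, we introduce \emph{admissible} functors $\Gamma \colon \Hot \to \Hot$, those preserving finite products, weak pullbacks and path components. In Section~\ref{sec:2}, we show that an admissible functor other than $\pi_0$ preserves fundamental groups.

Section~\ref{sec:3} constructs a natural map $X \to \Gamma X$. In Section~\ref{sec:4} we prove that this map is an equivalence, and obtain (a). Lastly, in Section~\ref{sec:5}, we take $\Gamma$ to be the global sections functor of an unknown model, and deduce (b) and (c).

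Statement (a) is the ``inspiring assumption'' of Grothendieck's \emph{Pursuing stacks} \cite[\S 28]{grothendieck}. Its analogues for derivators and for model categories follow from the universal property of the homotopy theory of spaces \cite{heller,dugger,cisinski:kan}, but that property uses the homotopy colimits which $\Hot$ forgets. Statement (b) is an unstable counterpart of Schwede's rigidity theorem \cite{schwede}: a stable model category whose homotopy category is that of spectra, as a \emph{triangulated} category, is Quillen equivalent to spectra. Our equivalence is not assumed to respect any structure, and it is the given equivalence that lifts. In general, homotopy categories do not determine their models \cite{dugger-shipley}. We know of no earlier proof of (a) or (b).

On the type-theoretic side, the closest results are the internal language theorems, conjectured in \cite{kl:theories}, which say that a model is determined by its quasi-category. This is proved in \cite{kapulkin-szumilo} for the type formers considered here, and in the recent preprints \cite{maruyama,petrowitsch} for theories with univalent universes. Statement (c) says that for the simplicial model the homotopy category is already enough.

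One difficulty recurs throughout. A weak pullback can carry arbitrary redundant components and homotopy, so there is no evident reason for $\Gamma$ to commute with loop spaces. We get around this by using fundamental groups, even when the space of interest is simply connected. Each class in $\pi_k \Gamma X$ is written as the image of a commutator with a loop, and weak pullbacks do control these commutators. The fiber of the fold map, used for this purpose, is familiar from Ganea's work on cogroups \cite{ganea}. The passage from groups to arbitrary spaces uses the Kan--Thurston theorem, and the idea of describing homotopy types in this way is from \cite{kan-thurston,bdh}.

\section{Admissible functors} \label{sec:1}

We pass freely between Kan complexes and CW complexes, and call both \emph{spaces}. Maps and homotopies are unbased unless we say otherwise, and connected spaces are nonempty.

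Fix an uncountable cardinal $\kappa$, or put $\kappa = \infty$. Let $\Hk \subseteq \Hot$ be the full subcategory of spaces equivalent to a complex with fewer than $\kappa$ cells, so that $\Hot_\infty = \Hot$. For infinite $\lambda$, a space is equivalent to a complex with at most $\lambda$ cells exactly when its set of components and all its homotopy groups have size at most $\lambda$. Hence $\Hk$ is closed under homotopy pullbacks. Every space to which we apply $\Gamma$ will lie in $\Hk$.

\begin{definition}
A commutative square in a category is a \emph{weak pullback} if every cone on its cospan factors through it, not necessarily uniquely. A functor $\Gamma \colon \Hk \to \Hot$ is \emph{admissible} if:
\begin{enumerate}[1.]
\item it preserves finite products, including the terminal object $1$;
\item it sends homotopy pullback squares to weak pullbacks in $\Hot$;
\item for each $X$, the map $\pi_0 X = [1,X] \to [\Gamma 1, \Gamma X] = \pi_0 \Gamma X$ is a bijection.
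\end{enumerate}
\end{definition}

Homotopy pullbacks are weak pullbacks in $\Hot$, so the inclusion $\Hk \to \Hot$ is admissible. So is $\pi_0$. Theorem~\ref{thm:rigidity} will show that there are no other examples. Until then, we fix an admissible functor $\Gamma$.

Two consequences of the definition will be used often. First, $\Gamma$ preserves null-homotopic maps. Second, if $P \to X$ is the homotopy fiber of a map from $X$ to a connected space $Y$, then any map $U \to \Gamma X$ which becomes null in $\Gamma Y$ factors through $\Gamma P$ up to homotopy.

\begin{lemma} \label{lemma:discrete}
If $I$ is discrete, then $\Gamma I \simeq I$. For any $X$, the space $\Gamma X$ is the disjoint union of the spaces $\Gamma X_0$, for $X_0$ a component of $X$.
\end{lemma}

\begin{proof}
Fix $i \in I$, and let $Y$ be the corresponding component of $\Gamma I$. Define $m \colon I \times I \to I$ by $m(x,x) = x$ and $m(x,y) = i$ for $x \neq y$. Then $\Gamma m$ restricts to a map $Y \times Y \to Y$ which is null on both axes and homotopic to the identity on the diagonal. So all homotopy groups of $Y$ vanish.

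Now let $Y$ be the component of $\Gamma X$ corresponding to $X_0$. Since $X_0$ is a retract of $X$, the map $\Gamma X_0 \to Y$ has a left inverse. Since $X_0$ is a homotopy fiber of $X \to \pi_0 X$, and $\Gamma(\pi_0 X)$ is discrete, it also has a right inverse.
\end{proof}

So we may concentrate on connected spaces. As $\Gamma$ acts only on unbased homotopy classes, base points need some care.

\begin{notation}
For each connected $X$, choose base points in $X$ and $\Gamma X$, and put $h_k X := \pi_k \Gamma X$ for $k \geq 1$. We write $\gamma \cdot x$ for the action of $\gamma \in h_1 X$ on $x \in h_k X$; for $k = 1$ this is conjugation.

A \emph{pointing} of a map $f \colon X \to Y$ of connected spaces is the family of homomorphisms $f_* \colon h_k X \to h_k Y$ induced by some based representative of $\Gamma f$. Given one pointing $f_*$, the others are the $\gamma \cdot f_*$ with $\gamma \in h_1 Y$.

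Consequently, if $gf \simeq m$ and pointings of all three maps are given, we can achieve $g_* f_* = m_*$ by changing only $g_*$. If $g_*$ is surjective on $h_1$, we can instead change only $f_*$.
\end{notation}

\begin{definition}
A \emph{split fibration} over a connected space $X$ is a fibration $p \colon E \to X$ which has a section and whose fiber $F$ is connected. We write $\iota \colon F \to E$ for the inclusion of the fiber, and $a \colon \Omega X \times F \to F$ for the holonomy action.
\end{definition}

Because of the section, the connecting map $a(-,\ast) \colon \Omega X \to F$ of a split fibration is null.

\begin{lemma} \label{lemma:exact}
For a split fibration, any pointings of $\iota$ and $p$ give exact sequences
\[ 1 \longrightarrow h_k F \xrightarrow{\ \iota_*\ } h_k E \xrightarrow{\ p_*\ } h_k X \longrightarrow 1 \qquad (k \geq 1). \]
\end{lemma}

\begin{proof}
The map $p_*$ is onto because $p$ has a section, and $p_* \iota_*$ is trivial because $p\iota$ is null. A map $S^k \to \Gamma F$ which becomes null in $\Gamma E$ factors through the null map $\Gamma \Omega X \to \Gamma F$, so $\iota_*$ is injective.

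Finally, let $U$ be the homotopy fiber of $\Gamma p$. The map $U \to \Gamma E$ factors through $\Gamma \iota$ up to homotopy. So $\ker p_* \subseteq \gamma \cdot \operatorname{im} \iota_*$ for some $\gamma \in h_1 E$. As $\ker p_*$ is invariant under $h_1 E$, it is contained in $\operatorname{im} \iota_*$.
\end{proof}

\begin{lemma} \label{lemma:holonomy}
For a split fibration, consider $\Gamma a \colon \Gamma \Omega X \times \Gamma F \to \Gamma F$.
\begin{enumerate}[1.]
\item Its restriction to $\Gamma\Omega X \times \{\ast\}$ is null. For $g \in \pi_1 X = \pi_0 \Gamma \Omega X$, its restriction to $\{g\} \times \Gamma F$ is $\Gamma(a(g,-))$.
\item If $v, v' \colon U \to \Gamma F$ become homotopic in $\Gamma E$, then $v' \simeq \Gamma a \circ (u,v)$ for some $u \colon U \to \Gamma \Omega X$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part 1 holds because $\Gamma$ preserves finite products. For part 2, apply $\Gamma$ to the homotopy pullback square
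\[\xymatrix{ \Omega X \times F \ar[r]^-{a} \ar[d]_{\pr} & F \ar[d]^{\iota} \\
 F \ar[r]_{\iota} & E }\]
and factor the cone $(v,v')$ through the resulting weak pullback.
\end{proof}

The next lemma is the source of all our upper bounds on the groups $h_k X$. We write these groups multiplicatively in it, so as to treat all $k \geq 1$ at once.

\begin{lemma} \label{lemma:commutator}
For every connected $X$ there are a split fibration $F \to E \to X$ with section $s$, a map $e \colon F \to X$, pointings of all these maps, and an element $t \in h_1 F$, with the following properties. Regard $h_k F$ as a subgroup of $h_k E$. Then $e_* t = 1$, and for all $k \geq 1$ and $x \in h_k X$ the element
\[ \delta(x) := (s_* x)\,(t \cdot s_* x)^{-1} \]
lies in $h_k F$ and satisfies $e_* \delta(x) = x$.
\end{lemma}

\begin{proof}
Let $i_1, i_2 \colon X \to X \vee X$ be the inclusions, let $\nabla \colon X \vee X \to X$ be the fold map, and let $r \colon X \vee X \to X$ collapse the second summand. Form $E$ by attaching a cylinder $X \times [0,1]$ to $X \vee X$ along $i_1$ and $i_2$, and let $j \colon X \vee X \to E$ be the inclusion. Extend $\nabla$ to $p \colon E \to X$ using the projection of the cylinder, and put $s := j i_1$. By construction, $s \simeq j i_2$.

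Replacing $\nabla$ and $p$ by fibrations, we get two split fibrations and a map between them:
\[\xymatrix{ F' \ar[r]^-{\iota'} \ar[d]_{j'} & X \vee X \ar[r]^-{\nabla} \ar[d]^{j} & X \ar@{=}[d] \\
 F \ar[r]_{\iota} & E \ar[r]_{p} & X. }\]
Taking homotopy fibers over $X$ preserves homotopy pushouts \cite{mather}, so $F$ is obtained from $F'$ by attaching one arc. As $F'$ is connected, $j'$ has a retraction. Hence there is a map $e \colon F \to X$ with $e j' \simeq r \iota'$.

Choose pointings of $\iota'$, $\nabla$, $j$ and $j'$ arbitrarily. Then choose pointings of $\iota$, $p$, $i_1$, $i_2$, $r$ and $e$, in that order, so that
\begin{gather*}
\iota_* j'_* = j_* \iota'_*, \qquad p_* j_* = \nabla_*, \qquad \nabla_* i_{1*} = \nabla_* i_{2*} = \id, \\
r_* i_{1*} = \id, \qquad e_* j'_* = r_* \iota'_*.
\end{gather*}
Put $s_* := j_* i_{1*}$. Note that $r_* i_{2*}$ is trivial. By Lemma~\ref{lemma:exact}, for $d \in \ker \nabla_*$ of any degree $k$,
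\begin{equation} \label{eq:e}
 j_* d \in h_k F \qquad \text{and} \qquad e_*(j_* d) = r_* d.
\end{equation}

Since $j i_2 \simeq s$, there is $t \in h_1 E$ with
\begin{equation} \label{eq:t}
 j_* i_{2*} = t \cdot s_*.
\end{equation}
Applying $p_*$ shows that $p_* t$ acts trivially on every $h_k X$. So \eqref{eq:t} still holds if we replace $t$ by $t\, (s_* p_* t)^{-1}$, and we may assume $t \in \ker p_* = h_1 F$.

Next put $w := e_* t$ and $d := (i_{1*} w)^{-1} (i_{2*} w)$. Then $\nabla_* d = 1$ and $r_* d = w^{-1}$. Replace $i_{2*}$ by $d \cdot i_{2*}$, and $t$ by $(j_* d)\, t$. All the displayed equations remain true, and now $e_* t = w^{-1} w = 1$.

Finally, \eqref{eq:t} gives $\delta(x) = j_* \big( (i_{1*} x)(i_{2*} x)^{-1} \big)$. The argument of $j_*$ lies in $\ker \nabla_*$ and is sent to $x$ by $r_*$, so \eqref{eq:e} completes the proof.
\end{proof}

\begin{corollary} \label{cor:dichotomy}
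If $h_1 X = 1$ for every connected $X$, then $\Gamma \cong \pi_0$.
\end{corollary}

\begin{proof}
In Lemma~\ref{lemma:commutator} we then have $t = 1$, so $x = e_* \delta(x) = 1$ for all $x \in h_k X$. Now use Lemma~\ref{lemma:discrete}.
\end{proof}

From here until Theorem~\ref{thm:rigidity}, we assume that $h_1 F_0 \neq 1$ for some connected space $F_0$.

\section{Preservation of fundamental groups} \label{sec:2}

For two homomorphisms with the same source and target, write $\phi \sim \psi$ if they differ by an inner automorphism of the target. This section is devoted to the following theorem.

\begin{theorem} \label{thm:pi1}
There are isomorphisms $\theta_X \colon \pi_1 X \to h_1 X$, for connected $X$, such that $\theta_Y \circ \pi_1 f \sim f_* \circ \theta_X$ for every based map $f \colon X \to Y$.
\end{theorem}

We have as yet no map in either direction between the two groups. We compare them by letting both act on the same object.

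\begin{definition}
A split fibration $\xi = (F \to E \to X)$ has two \emph{monodromy} homomorphisms
\[ \mu_\xi \colon \pi_1 X \to \Out(h_1 F), \qquad \nu_\xi \colon h_1 X \to \Out(h_1 F). \]
The first sends $g$ to the outer automorphism induced by $\Gamma(a(g,-))$. The second is the outer action associated to the extension of Lemma~\ref{lemma:exact}, with $k = 1$.

The map $\nu_\xi$ depends on the pointings of $\iota$ and $p$. Changing them precomposes it with an inner automorphism of $h_1 X$, and every inner automorphism arises in this way. We say that a homomorphism $\theta \colon \pi_1 X \to h_1 X$ \emph{fits} $\xi$ if $\nu_\xi \theta = \mu_\xi$ for some choice of pointings.
\end{definition}

\begin{lemma} \label{lemma:same-image}
The homomorphisms $\mu_\xi$ and $\nu_\xi$ have the same image.
\end{lemma}

\begin{proof}
An automorphism $\beta$ of $h_1 F$ represents an element of the image of $\nu_\xi$ exactly when $\iota_* \beta \sim \iota_*$. Since $\iota \circ a(g,-) \simeq \iota$, this holds for the representatives of each $\mu_\xi(g)$.

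Conversely, suppose that $\iota_* \beta \sim \iota_*$. Take a wedge of circles $U$ and a based map $v \colon U \to \Gamma F$ which is onto on $\pi_1$. Choose $v' \colon U \to \Gamma F$ with $\pi_1 v' = \beta \circ \pi_1 v$. Then $v$ and $v'$ become homotopic in $\Gamma E$, so $v' \simeq \Gamma a \circ (u,v)$ for some $u$, by Lemma~\ref{lemma:holonomy}. The map $u$ lands in one component $g$ of $\Gamma \Omega X$. By part 1 of that lemma, the homomorphism
\[ \pi_1(\Gamma \Omega X, g) \times h_1 F \to h_1 F \]
induced by $\Gamma a$ is trivial on the first factor and represents $\mu_\xi(g)$ on the second. Thus $\beta \circ \pi_1 v \sim \mu_\xi(g) \circ \pi_1 v$, and so $\beta$ represents $\mu_\xi(g)$.
\end{proof}

\begin{lemma} \label{lemma:monodromy-natural}
Suppose given split fibrations $\xi$ and $\xi'$, a based map $f$, and a map of fibrations
\[\xymatrix{ F \ar[r]^{\iota} \ar[d]_{\varphi} & E \ar[r]^{p} \ar[d]^{\tilde f} & X \ar[d]^{f} \\
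 F' \ar[r]_{\iota'} & E' \ar[r]_{p'} & X'. }\]
For any pointings of $\iota$, $p$, $\varphi$ and $f$, there are pointings of $\iota'$ and $p'$ such that, for all $g \in \pi_1 X$ and $x \in h_1 X$,
\[ \varphi_* \circ \mu_\xi(g) \sim \mu_{\xi'}(\pi_1 f (g)) \circ \varphi_*, \qquad
   \varphi_* \circ \nu_\xi(x) \sim \nu_{\xi'}(f_* x) \circ \varphi_*. \]
\end{lemma}

\begin{proof}
The first relation follows by applying $\Gamma$ to the naturality of holonomy. For the second, take any pointing of $\tilde f$, and choose $\iota'_*$ and $p'_*$ so that $\iota'_* \varphi_* = \tilde f_* \iota_*$ and $p'_* \tilde f_* = f_* p_*$. We then have a morphism of group extensions, which respects the outer actions.
\end{proof}

\begin{lemma} \label{lemma:product}
Let $\xi \times \zeta$ be the fiber product of two split fibrations over $X$. If $\mu_\xi$ is injective, then so is $\mu_{\xi \times \zeta}$, and likewise for $\nu$. Any $\theta$ which fits $\xi \times \zeta$ also fits $\xi$.
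\end{lemma}

\begin{proof}
Apply Lemma~\ref{lemma:monodromy-natural} to the projection $\xi \times \zeta \to \xi$, with $f_* = \id$. Here $\varphi$ has a section, so $\varphi_*$ is onto. An outer automorphism $\beta$ of the target of $\varphi_*$ is therefore determined by the $\sim$-class of $\beta \circ \varphi_*$. So $\mu_{\xi \times \zeta}(g) = 1$ implies $\mu_\xi(g) = 1$, and similarly for $\nu$; and $\mu_{\xi \times \zeta}(g) = \nu_{\xi \times \zeta}(x)$ implies $\mu_\xi(g) = \nu_\xi(x)$.
\end{proof}

\begin{lemma} \label{lemma:faithful}
Over every connected $X$ there is a split fibration $\xi_X$ for which both monodromies are injective.
\end{lemma}

\begin{proof}
By Lemma~\ref{lemma:product}, we can treat the two monodromies separately.

For $\nu$, take the fibration of Lemma~\ref{lemma:commutator}. Suppose $\nu(x) = 1$. Then $(s_* x)\, t\, (s_* x)^{-1} = \delta(x)\, t$ is conjugate to $t$ within $h_1 F$. Applying $e_*$ shows that $x$ is conjugate to $1$, so $x = 1$.

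For $\mu$, let $F$ be a wedge of copies of $F_0$ indexed by $\pi_1 X$, with $\pi_1 X$ permuting the summands by translation. Take the bundle with fiber $F$ associated to the universal cover of $X$; the wedge point gives a section. Let $i \colon F_0 \to F$ and $r \colon F \to F_0$ be the inclusion of one summand and the collapse onto it. Then $ri = \id$, whereas $r \circ a(g,-) \circ i$ is null for $g \neq 1$. Since $h_1 F_0 \neq 1$, we get $\mu(g) \neq 1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pi1}]
If both monodromies of a split fibration are injective, then by Lemma~\ref{lemma:same-image} the homomorphisms which fit it form a single $\sim$-class, and are isomorphisms. Choose $\theta_X$ fitting $\xi_X$.

We claim that $\theta_X$ fits every split fibration $\zeta$ over $X$. By Lemma~\ref{lemma:product}, both monodromies of $\xi_X \times \zeta$ are injective, so some $\theta$ fits it. This $\theta$ fits both $\xi_X$ and $\zeta$. Hence $\theta \sim \theta_X$, and the claim follows.

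Now let $f \colon X \to Y$ be based. Apply Lemma~\ref{lemma:monodromy-natural} to $f^* \xi_Y \to \xi_Y$, with $\varphi_* = \id$. Since $\theta_X$ fits $f^* \xi_Y$, for suitable pointings we have
\[ \nu_{\xi_Y} \circ f_* \circ \theta_X = \nu_{f^* \xi_Y} \circ \theta_X = \mu_{f^* \xi_Y} = \mu_{\xi_Y} \circ \pi_1 f. \]
For these pointings, $\mu_{\xi_Y} = \nu_{\xi_Y} \circ \theta'$ with $\theta' \sim \theta_Y$. It remains to cancel the injection $\nu_{\xi_Y}$.
\end{proof}

\section{The comparison map} \label{sec:3}

To turn $\theta$ into a map of spaces, we first need some control of the groups $h_k X$ for $k \geq 2$.

Let $M$ be a product of spheres of positive dimensions, with total dimension $k \geq 2$. Let $M_0$ be its $(k-1)$-skeleton in the product cell structure, and let $q \colon M \to S^k$ collapse $M_0$. For a based connected space $W$, pinching off a sphere from the top cell defines an action of $\pi_k W$ on the based homotopy classes of maps $v \colon M \to W$. We denote it by $z \ast v$. It is natural in $W$, and $z \ast \mathrm{const} = zq$.

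\begin{lemma} \label{lemma:top-cell} \
\begin{enumerate}[1.]
\item Based maps $M \to W$ which are based homotopic on $M_0$ lie in the same orbit of $\pi_k W$.
\item If $zq \simeq z'q$ as unbased maps, then $z$ and $z'$ lie in the same orbit of $\pi_1 W$.
\item Suppose $M = S^{k-1} \times S^1$, and let $\pr \colon M \to S^1$ be the second projection. For $t \in \pi_1 W$ and $y \in \pi_k W$, we have $(y - t \cdot y) \ast (t \circ \pr) \simeq t \circ \pr$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part 1 is part of the exactness of the Puppe sequence. By the same sequence, the stabiliser of the constant map is the image of $[\Sigma M_0, W]_* \to \pi_k W$. This image is zero, because $\Sigma M_0$ is a retract of $\Sigma M$. An unbased homotopy $zq \simeq z'q$ gives a based homotopy $zq \simeq (\gamma \cdot z') q$ for some $\gamma$, so part 2 follows.

For part 3, recall from obstruction theory that altering a map on the top cell by a coboundary does not change its homotopy class. Here the cochains have local coefficients $\pi_k W$, pulled back along $t \circ \pr$. The coboundaries of the cochains supported on the cell $S^{k-1}$ make up the subgroup $(1-t)\, \pi_k W$.
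\end{proof}

\begin{proposition} \label{prop:desuspend}
Let $X$ be connected, and take $F$, $e$ and $t$ from Lemma~\ref{lemma:commutator}. Put $b := ea \colon \Omega X \times F \to X$. Let $k \geq 2$ and $M = S^{k-1} \times S^1$. Then for each $x \in h_k X$ there is a map $u \colon M \to \Gamma \Omega X$ with
\[ xq \simeq \Gamma b \circ (u,\, t \circ \pr). \]
\end{proposition}

\begin{proof}
Consider the maps $v := t \circ \pr$ and $v' := \delta(x) \ast v$ from $M$ to $\Gamma F$. In $h_k E$ we have $\delta(x) = s_* x - t \cdot s_* x$. So $v$ and $v'$ become homotopic in $\Gamma E$, by part 3 of Lemma~\ref{lemma:top-cell}. Lemma~\ref{lemma:holonomy} now gives $u$ with $v' \simeq \Gamma a \circ (u,v)$. On the other hand, $e_* t = 1$ and $e_* \delta(x) = x$, so $\Gamma e \circ v' \simeq x \ast \mathrm{const} = xq$.
\end{proof}

Call a space \emph{aspherical} if it is connected and its homotopy groups vanish above degree $1$.

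\begin{corollary} \label{cor:aspherical}
For aspherical $A$ there are equivalences $\eta_A \colon A \to \Gamma A$, natural in $A$.
\end{corollary}

\begin{proof}
Take $X = A$ in Proposition~\ref{prop:desuspend}. By Lemma~\ref{lemma:discrete}, $\Gamma \Omega A$ is discrete, so $u$ is homotopic to a constant. Thus $xq$ factors up to homotopy through $\pr \colon M \to S^1$. Since $xq$ is null on the circle $\{\ast\} \times S^1$, it is null, and $x = 0$ by part 2 of Lemma~\ref{lemma:top-cell}.

So $\Gamma A$ is aspherical. Homotopy classes of maps between aspherical spaces correspond to $\sim$-classes of homomorphisms. Hence the isomorphisms $\theta_A$ of Theorem~\ref{thm:pi1} define the required equivalences.
\end{proof}

We extend $\eta$ to all spaces using two classical results, which we quote without proof. A map is \emph{acyclic} if its homotopy fibers have the integral homology of a point. Such maps are evidently stable under homotopy pullback.

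\begin{lemma}[Kan--Thurston, {\cite{kan-thurston}}] \label{lemma:kt}
For every connected space $X$ there are a group $G$ and an acyclic map $BG \to X$.
\end{lemma}

\begin{lemma}[{\cite[\S 3]{hausmann-husemoller}}] \label{lemma:acyclic}
Let $c \colon A \to X$ be an acyclic map of connected spaces. For every $W$, the map $c^* \colon [X,W] \to [A,W]$ is injective. Its image consists of the maps which kill the kernel of $\pi_1 c$.
\end{lemma}

\begin{remark} \label{rem:size}
If $X \in \Hk$, we can take $BG \in \Hk$ in Lemma~\ref{lemma:kt}. Indeed, suppose $X$ has at most $\lambda$ cells, with $\lambda < \kappa$ infinite. For a subgroup $H \leq G$, let $P_H$ be the homotopy fiber of $BH \to X$. Its homology commutes with directed unions in $H$, and has size at most $\lambda$ if $H$ does. Since $P_G$ is acyclic, each $H$ of size at most $\lambda$ lies in some $H'$ of size at most $\lambda$ such that $P_H \to P_{H'}$ is zero on reduced homology. Iterate this countably many times, and replace $G$ by the union.
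\end{remark}

\begin{proposition} \label{prop:eta}
The maps $\eta_A$ extend to a natural transformation $\eta_X \colon X \to \Gamma X$ on $\Hk$. It induces isomorphisms on $\pi_0$ and on all fundamental groups.
\end{proposition}

\begin{proof}
By Lemma~\ref{lemma:discrete}, it is enough to treat connected spaces. For each such $X$ choose an acyclic map $c_X \colon A_X \to X$ in $\Hk$ with $A_X$ aspherical, taking the identity if $X$ is itself aspherical. All equations below are in $\Hot$.

If $\ell \colon S^1 \to A_X$ is a loop with $c_X \ell$ null, then $\Gamma c_X \circ \eta_{A_X} \circ \ell = \Gamma(c_X \ell) \circ \eta_{S^1}$ is null too. So by Lemma~\ref{lemma:acyclic} there is a unique $\eta_X$ with $\eta_X c_X = \Gamma c_X \circ \eta_{A_X}$.

Given $f \colon X \to Y$, let $P$ be the homotopy pullback of $f c_X$ and $c_Y$. The projection $P \to A_X$ is acyclic, so $P$ is connected. Composing the two projections with $c_P$ gives maps $m \colon A_P \to A_X$ and $m' \colon A_P \to A_Y$ with $f c_X m = c_Y m'$. Naturality on aspherical spaces gives
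\[ \eta_Y f c_X m = \eta_Y c_Y m' = \Gamma(c_Y m') \circ \eta_{A_P} = \Gamma(f c_X m) \circ \eta_{A_P} = \Gamma f \circ \eta_X c_X m. \]
As $c_X m$ is a composite of acyclic maps, Lemma~\ref{lemma:acyclic} lets us cancel it. So $\eta$ is natural.

Finally, the map $X \to B\pi_1 X$ induces an isomorphism on $\pi_1$, and hence on $h_1$ by Theorem~\ref{thm:pi1}. Since $\eta_{B\pi_1 X}$ is an equivalence, $\pi_1 \eta_X$ is an isomorphism.
\end{proof}

\section{Rigidity} \label{sec:4}

\begin{proposition} \label{prop:equivalence}
Each $\eta_X$ is an equivalence.
\end{proposition}

\begin{proof}
Let $k \geq 2$. Assume inductively that $\eta$ induces isomorphisms on $\pi_j$ for $j < k$, for all spaces and all base points. We prove the same for $\pi_k$. As before, we need only consider connected $X$.

\emph{Surjectivity.} Let $x \in h_k X$ and $M = S^{k-1} \times S^1$. By Proposition~\ref{prop:desuspend}, $xq \simeq \Gamma b \circ (u, t \circ \pr)$ for some $u \colon M \to \Gamma \Omega X$.

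By the inductive hypothesis, $t \simeq \eta t_0$ for a loop $t_0$ in $F$. Likewise, after a homotopy of $u$, its restriction to $M_0 = S^{k-1} \vee S^1$ is $\eta u_0$ for some $u_0 \colon M_0 \to \Omega X$. Whitehead products (commutators, if $k = 2$) vanish in every component of $\Omega X$, so $u_0$ extends over $M$. Part 1 of Lemma~\ref{lemma:top-cell} then gives $u \simeq z \ast (\eta u_0)$ for some $z \in \pi_k \Gamma \Omega X$. Hence
\[ (u,\, t \circ \pr) \simeq (z,0) \ast \big( \eta_{\Omega X \times F} \circ (u_0,\, t_0 \circ \pr) \big). \]
By part 1 of Lemma~\ref{lemma:holonomy}, $\Gamma b$ sends $(z,0)$ to zero. So naturality of $\eta$ gives
\[ xq \simeq \eta_X \psi, \qquad \text{where } \psi := b \circ (u_0,\, t_0 \circ \pr) \colon M \to X. \]

Now $xq$ is null on $M_0$, and $\eta_X$ is injective on $\pi_1$ and $\pi_{k-1}$. So $\psi$ is null on $M_0$, and therefore $\psi \simeq yq$ for some $y \in \pi_k X$. By part 2 of Lemma~\ref{lemma:top-cell}, $x$ and $\eta_X y$ lie in the same orbit of $h_1 X$. Since $\eta_X$ is onto on $\pi_1$, the class $x$ is in the image of $\pi_k X$.

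\emph{Injectivity.} Suppose that $y \in \pi_k X$ and that $\eta_X y$ is null. This time let $M$ be the torus $(S^1)^k$. Put $f := yq \colon M \to X$, and let $n \colon P \to M$ be the homotopy fiber of $f$.

The map $\Gamma f \circ \eta_M \simeq \eta_X f$ is null, so $\eta_M \simeq \Gamma n \circ w$ for some $w \colon M \to \Gamma P$. We already know that $\eta_P$ is bijective on $\pi_j$ for $j < k$ and onto on $\pi_k$. Since $M$ has dimension $k$, it follows that $w \simeq \eta_P \sigma$ for some $\sigma \colon M \to P$. Thus $\eta_M \simeq \eta_M n \sigma$.

But $M$ is aspherical, so $\eta_M$ is an equivalence and $n \sigma \simeq \id$. Hence $f \simeq f n \sigma$ is null, and $y = 0$ by part 2 of Lemma~\ref{lemma:top-cell}.
\end{proof}

\begin{lemma} \label{lemma:center}
The identity functor of $\Hk$ has no nontrivial natural automorphism.
\end{lemma}

\begin{proof}
Let $\tau$ be a natural automorphism, and let $d = \pm 1$ be its degree on $S^1$. Take a nontrivial group $G$ of size less than $\kappa$, and let $K$ be the free product of $G$ with an infinite cyclic group $\langle t \rangle$. By naturality, $\tau_{BK}$ is represented by an automorphism $\phi$ of $K$ which restricts to an automorphism of $G$ representing $\tau_{BG}$. Also by naturality, $\phi(x)$ is conjugate to $x^d$ for every $x \in K$.

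Write $\phi(t) = w t^d w^{-1}$, where the reduced word $w$ does not end in a power of $t$. For $1 \neq g \in G$, the element $\phi(gt) = \phi(g)\, w t^d w^{-1}$ is conjugate to $(gt)^d$, and so to $g^d t^d$. In a free product, the cyclically reduced conjugates of a cyclically reduced word of length at least two are its cyclic permutations \cite[Ch.~IV, \S 1]{lyndon-schupp}. If $w \notin G$, then the cyclic reduction of $\phi(gt)$ has length greater than two. So $w \in G$, and $w^{-1} \phi(g) w = g^d$ for all $g \in G$.

Taking $G$ nonabelian excludes $d = -1$. So $\phi$ is inner on $G$, and $\tau$ is the identity on all aspherical spaces. For connected $X$, choose an acyclic map $c \colon BG \to X$ in $\Hk$. Then $\tau_X c = c$, so $\tau_X = \id$ by Lemma~\ref{lemma:acyclic}. The general case follows by restricting to components.
\end{proof}

\begin{theorem} \label{thm:rigidity}
An admissible functor $\Gamma \colon \Hk \to \Hot$ is isomorphic either to $\pi_0$ or to the inclusion. In the second case the isomorphism is unique.
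\end{theorem}

\begin{proof}
If $h_1$ vanishes identically, use Corollary~\ref{cor:dichotomy}. Otherwise, Propositions~\ref{prop:eta} and~\ref{prop:equivalence} give an isomorphism with the inclusion, which is unique by Lemma~\ref{lemma:center}.
\end{proof}

\begin{corollary} \label{cor:grothendieck}
Every self-equivalence of $\Hk$ is uniquely isomorphic to the identity.
\end{corollary}

\begin{proof}
A self-equivalence preserves finite products, the functor $[1,-]$, and weak pullbacks in $\Hk$. A weak pullback in $\Hk$ is also one in $\Hot$, since the homotopy pullback of its cospan lies in $\Hk$ and factors through it. So a self-equivalence is admissible. Being essentially surjective, it is not isomorphic to $\pi_0$.
\end{proof}

\section{Uniqueness of the simplicial model} \label{sec:5}

Write $\Spc$ for the quasi-category of spaces, and $\Spc_\kappa$ for its full subcategory on the objects of $\Hk$. All quasi-categories are assumed locally small. The following lemma is a form of Cisinski's approximation theorem \cite[\S 7.6]{cisinski:book}; compare also \cite[\S 3]{kl:theories}. We give the short proof.

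\begin{lemma} \label{lemma:approximation}
Let $G \colon \cC \to \cD$ be a functor preserving finite limits, between quasi-categories which have them. If $\Ho G$ is fully faithful, then so is $G$.
\end{lemma}

\begin{proof}
Consider the maps $\Map(A,X) \to \Map(GA,GX)$, which are bijective on $\pi_0$. Since $G$ preserves the cotensors $X^{S^n}$, these maps are also bijective on unbased homotopy classes of maps from $S^n$. So they are injective on all homotopy groups. For $X = A$ they are moreover bijective on $\pi_1$ at the identity, since there both groups are abelian.

Given $f \colon A \to X$, put $Y := A \times_X X^{S^n}$. Then $\pi_n(\Map(A,X),f)$ is the set of components of the fiber of $\Map(A,Y) \to \Map(A,A)$ over the identity, and similarly in $\cD$. The map between these two fibrations is bijective on components of the total spaces and of the bases, and on $\pi_1$ of the bases at the identity. So it is onto on components of the fibers.
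\end{proof}

\begin{theorem} \label{thm:enhancement}
Let $\cC$ be a quasi-category with finite limits, and let $\Phi \colon \Ho \cC \to \Hk$ be an equivalence of categories. Then $G := \Map_\cC(1,-)$ is an equivalence $\cC \to \Spc_\kappa$, and there is a unique isomorphism $\Ho G \cong \Phi$.
\end{theorem}

\begin{proof}
Let $\Psi$ be a quasi-inverse of $\Phi$, and put $\Gamma := \Ho G \circ \Psi \colon \Hk \to \Hot$. We check that $\Gamma$ is admissible. Finite products in $\cC$ are products in $\Ho \cC$, and $G$ preserves them. Also $\pi_0 \Gamma X = [1, \Psi X] \cong \pi_0 X$.

Next, $\Psi$ takes a homotopy pullback square to a weak pullback $Q$ in $\Ho \cC$. Lift its cospan to $\cC$, and let $P$ be the pullback there. The cone $P$ factors through $Q$ in $\Ho \cC$. Since $GP$ is a homotopy pullback, every cone in $\Hot$ on the image of the cospan factors through $GP$, and hence through $GQ$. So $\Gamma$ is admissible.

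Suppose that $\Gamma \cong \pi_0$. Let $C_3 \subseteq S_3$ be the subgroup of order three, and form $P$ as above for the cospan
\[ BC_3 \longrightarrow BS_3 \longleftarrow BC_3. \]
Then $GP$ is a homotopy pullback of contractible spaces, so $\Phi P$ is connected. Its two projections induce homomorphisms $\pi_1 \Phi P \to C_3$ which are conjugate in $S_3$, so they are either equal or inverse to each other. But pullbacks in $\cC$ are weak pullbacks in $\Ho \cC$. So both of the cones $(\id, \id)$ and $(\id, \text{inversion})$ with vertex $BC_3$ factor through $\Phi P$, which is a contradiction.

By Theorem~\ref{thm:rigidity}, $\Gamma$ is therefore uniquely isomorphic to the inclusion, so $\Ho G$ is uniquely isomorphic to $\Phi$. In particular, $G$ has essential image $\Spc_\kappa$, and it is fully faithful by Lemma~\ref{lemma:approximation}.
\end{proof}

The assumption of finite limits cannot simply be dropped, as the nerve of $\Hk$ itself shows.

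\begin{corollary} \label{cor:model-cats}
Let $\cM$ be a model category whose homotopy category is equivalent to $\Hot$. Then there is a Quillen equivalence $\sSets \rightleftarrows \cM$ whose right derived functor is isomorphic to the given equivalence.
\end{corollary}

\begin{proof}
A cosimplicial frame on a cofibrant replacement of the terminal object defines a Quillen adjunction $\sSets \rightleftarrows \cM$ \cite[Ch.~5]{hovey}. Its right derived functor is $\Map(1,-)$, computed in the localisation of $\cM$ at the weak equivalences \cite{dwyer-kan}. That localisation has finite limits \cite[\S 7.5]{cisinski:book}, so Theorem~\ref{thm:enhancement} applies.
\end{proof}

We now return to type theory. A contextual category $\bC$ with $\mathsf{Id}$-, $\mathsf{1}$- and $\Sigma$-types is a fibration category \cite[Thm.~3.2.5]{akl}. Its homotopy category $\Ho \bC$ consists of contexts and of substitutions up to pointwise propositional equality \cite[\S 2]{kl:theories}. We use the following properties of its localisation $L\bC$ at the equivalences, valid for any fibration category \cite[\S\S 7.5--7.6]{cisinski:book}. It is a quasi-category with finite limits. The functor $\bC \to L\bC$ preserves the terminal object and pullbacks along fibrations. And the category of fibrations over an object $\Delta$ localises to the slice $L\bC_{/\Delta}$.

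Following \cite{gepner-kock}, call a family $E \to B$ in $\bC$ \emph{univalent} if, for each $A$, pullback along maps $A \to B$ identifies $\Map(A,B)$ with a union of components of the maximal Kan complex $(L\bC_{/A})^{\simeq}$. This formulation does not need $\Pi$-types.

\begin{theorem} \label{thm:type-theory}
Let $\bC$ be a contextual category with $\mathsf{Id}$-, $\mathsf{1}$- and $\Sigma$-types. Every equivalence of categories $\Phi \colon \Ho \bC \to \Hk$ is induced by an equivalence $L\bC \simeq \Spc_\kappa$. Under this equivalence:
\begin{enumerate}[1.]
\item types in a context $\Delta$ correspond to Kan fibrations over $\Phi \Delta$ with total space in $\Hk$, with substitution, $\Sigma$-types and $\mathsf{Id}$-types corresponding to pullback, composition and fibered path spaces;
\item for each infinite regular cardinal $\alpha$ with $2^\alpha < \kappa$, the fibration $\pi \colon \UUt \to \UU$ of \cite{klv} corresponds to a univalent family in $\bC$;
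\item every univalent family in $\bC$ corresponds, for some $\alpha$, to the restriction of $\pi$ to a union of components of $\UU$.
\end{enumerate}
\end{theorem}

\begin{proof}
The first assertion is Theorem~\ref{thm:enhancement} for $L\bC$. Part 1 follows by passing to slices. Here we use that every fibration in $\bC$ is equivalent to the projection of a single type, by means of $\mathsf{1}$- and $\Sigma$-types, and that $\mathsf{Id}$-types are path objects.

For a space $A$ we have $(\Spc_{/A})^{\simeq} \simeq \Map(A, \Spc^{\simeq})$. So a family is univalent exactly when the corresponding Kan fibration is classified by an inclusion of components $B \to \Spc^{\simeq}$. This says that the path spaces of $B$ are the spaces of equivalences between fibers, which is univalence in the sense of \cite{klv}. The main theorem of that paper says that $\pi$ has this property. Since $\UU$ and $\UUt$ have at most $2^\alpha$ simplices, part 2 follows.

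For part 3, a univalent Kan fibration over $B$ is $\alpha$-small for some $\alpha$, and so is a pullback of $\pi$ along a map $B \to \UU$. Both $B$ and $\UU$ are then unions of components of $\Spc^{\simeq}$, compatibly with this map.
\end{proof}

\begin{remark}
For inaccessible $\kappa$, the simplicial model of \cite{kl:simplicial} built on the $\kappa$-small Kan fibrations has homotopy category $\Hk$. So, in the sense of Theorem~\ref{thm:type-theory}, it is the only model with that homotopy category. No univalence is assumed of $\bC$: once the closed types and their functions form the classical homotopy category, univalent universes are forced to exist. We have not addressed the corresponding questions for based spaces, or for other $\infty$-toposes.
\end{remark}

\end{document}
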